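\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\opH}{H}
\newcommand{\Hbul}{\opH^\bullet}
\newcommand{\zero}{{\overline{0}}}
\newcommand{\one}{{\overline{1}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gzero}{\g_{\zero}}
\newcommand{\gone}{\g_{\one}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\oF}{\overline{\mathcal{F}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\tV}{\widetilde{V}_r}
\newcommand{\ophi}{\overline{\phi}}
\newcommand{\eps}{\epsilon}
\newcommand{\bs}[1]{\boldsymbol{#1}}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
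\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title[Stable cohomology of Frobenius kernels]{The stable cohomology rings of the Frobenius kernels $GL_{m(r)}$ and $GL_{m|n(r)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We calculate the cohomology ring of the $r$-th Frobenius kernel of $GL_m$ in all degrees less than $m$, for every $r$ and in every positive characteristic $p$. In these degrees the homomorphism of Suslin, Friedlander, and Bendel identifies it with the ring of functions on the reduced variety of $r$-tuples of commuting matrices whose $p$-th powers are zero. For $p$ odd we make the same calculation for the supergroup $GL_{m|n}$ in degrees less than $\min(m,n)$. There the characteristic classes of Drupieski and Kujawa must be supplemented by $p^{r-1}$-th roots of the coefficients of a characteristic polynomial. As applications we obtain generators and relations, good filtrations with explicit multiplicities, and a detection theorem that makes no exception for nilpotent classes.
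\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $k$ be an algebraically closed field of characteristic $p>0$. In the mid 1980s, Friedlander and Parshall \cite{FP1} and Andersen and Jantzen \cite{AJ} calculated the cohomology of the first Frobenius kernel of a reductive group. If $p$ exceeds the Coxeter number, then it vanishes in odd degrees and is the coordinate ring of the nilpotent cone. Conditional results for smaller primes appear in \cite[Chapter 7]{BNPP}.

The higher Frobenius kernels have been much harder to understand. In 1997, Friedlander and Suslin \cite{FS} proved that their cohomology is finitely generated, by constructing universal classes for $GL_m$. Suslin, Friedlander, and Bendel \cite{SFB1,SFB2} showed that these classes define a homomorphism
\[
\ophi \colon k[V_r(GL_m)] \longrightarrow \Hbul(GL_{m(r)},k),
\]
where $V_r(GL_m)$ is the scheme of $r$-tuples $(\alpha_0,\dots,\alpha_{r-1})$ of commuting matrices with $\alpha_s^p=0$. They also showed that $\ophi$ induces a homeomorphism of spectra. That theorem is the foundation of support theory for infinitesimal group schemes, but it describes the ring only up to nilpotent elements and $p$-th roots, and it does not determine the individual cohomology groups. For $r\geq 2$, the calculations for reductive groups known to us concern $SL_2$ \cite{AJ,Ngo}, or degrees at most three \cite{BNP2,BNP3}, or large primes and degrees bounded by a small multiple of $p$ \cite{FP2,KSTY}.

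\subsection{The graded setting}

Suppose $p\geq 3$. Let $U=U_\zero\oplus U_\one=k^{m|n}$, and let $\g=\End_k(U)$. Drupieski \cite{Dru16} proved finite generation for finite supergroup schemes. Building on that work, Drupieski and Kujawa \cite{DK} constructed a homomorphism $\ophi\colon k[V_r]\to\Hbul(GL_{m|n(r)},k)$, where $V_r=V_r(GL_{m|n})$ is the scheme of tuples $(\alpha_0,\dots,\alpha_{r-1},\beta)\in(\gzero)^r\times\gone$ satisfying
\begin{equation}\label{eq:relations}
[\alpha_s,\alpha_{s'}]=[\alpha_s,\beta]=0,\qquad \alpha_0^p=\dots=\alpha_{r-2}^p=0,\qquad \alpha_{r-1}^p+\beta^2=0 .
\end{equation}
The entries of $\alpha_s$ have degree $2p^s$, and those of $\beta$ have degree $p^r$. By restricting to their multiparameter supergroups $\mathbb{M}_{r;f}$, they proved that the induced map of varieties is finite and surjective. They asked whether it is a homeomorphism, and whether the multiparameter supergroups detect nilpotence. The analogous questions for unipotent supergroups were answered in \cite{BIKP,DK21}. All of these are questions about cohomology modulo nilpotent elements. Our concern is the ring itself.

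\subsection{Main results}

We regard $\Hbul(GL_{m(r)},k)$ as a $GL_m$-module by removing the Frobenius twist. Given partitions $\lambda$ and $\mu$, let $[\lambda;\mu]$ be the weight $(\lambda_1,\lambda_2,\dots,0,\dots,-\mu_2,-\mu_1)$, and let $s_\lambda*s_\mu$ be the Kronecker product of the Schur functions (zero if $|\lambda|\neq|\mu|$). Write $\sigma_j(X)$ for the $j$-th elementary symmetric function of the eigenvalues of a matrix $X$.

\begin{thmA}
Let $p$ be any prime, let $r\geq1$, and let $i<m$.
\begin{enumerate}
\item The map $\ophi$ induces an isomorphism from the degree $i$ part of $k[V_r(GL_m)]_{\mathrm{red}}$ onto $\opH^i(GL_{m(r)},k)$. In particular, this group is zero if $i$ is odd.
\item In degrees less than $m$, the cohomology ring is the commutative ring generated by the entries of $\alpha_0,\dots,\alpha_{r-1}$, subject only to $[\alpha_s,\alpha_{s'}]=0$, $\alpha_s^p=0$, and $\sigma_j(\omega)=0$ for all $j\geq1$ and all nonempty words $\omega$ in the $\alpha_s$.
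\item The module $\opH^i(GL_{m(r)},k)$ has a good filtration. The multiplicity in it of the induced module $\nabla([\lambda;\mu])$ is the coefficient of $q^i$ in
$(s_\lambda*s_\mu)(q^2,q^4,\dots,q^{2p^r-2})$.
\item A class of degree $i$ that restricts to zero along every homomorphism $\mathbb{G}_{a(r)}\to GL_{m(r)}$ is zero.
\end{enumerate}
\end{thmA}

Thus in this range the character of the cohomology depends on $p$ and $r$ only through $p^r$. As $p^r\to\infty$, the formula in (3) becomes the stable formula for the nilpotent cone; cf.\ \cite{Sta}.

For supergroups the scheme $V_r$ needs a correction. Set $N=\min(m,n)$, and let
\[
\tV=\big\{(\alpha_0,\dots,\alpha_{r-1},\beta,t_1,\dots,t_N)\in V_r\times\mathbb{A}^N \;:\; t_j^{\,p^{r-1}}=\sigma_j(\alpha_{r-1}|_{U_\zero})\big\},
\]
with its reduced structure and with $\deg t_j=2j$. The projection $\tV\to V_r$ is bijective on $k$-points. Let $L=GL_m\times GL_n$.

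\begin{thmB}
Let $p\geq3$, let $m,n,r\geq1$, and let $i<N$. There are classes $c_j\in\opH^{2j}(GL_{m|n},k)$ for which the following statements hold.
\begin{enumerate}
\item The map $\ophi$ and the assignment $t_j\mapsto c_j$ induce an isomorphism of $L$-modules from the degree $i$ part of $k[\tV]$ onto $\opH^i(GL_{m|n(r)},k)$.
\item In degrees less than $N$, the relations among the $c_j$ and the entries of the $\alpha_s$ and $\beta$ are generated by \eqref{eq:relations} and by the $L$-invariant polynomials that vanish on $\tV$.
\item The $L$-module $\opH^i(GL_{m|n(r)},k)$ has a good filtration, with multiplicities given by Corollary~\ref{cor:character}.
\item A class of degree $i$ that restricts to zero along every homomorphism $\mathbb{M}_{r;f}\to GL_{m|n(r)}$, for every $f$, is zero.
\end{enumerate}
\end{thmB}

Every representation of a supergroup scheme of height at most $r$ factors through a Frobenius kernel $GL_{m|n(r)}$. So the theorems list all characteristic classes of such representations in the stable range, together with all universal relations among them.

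The proof recovers the cohomology of the Frobenius kernel from the cohomology of the whole group with coefficients in Frobenius twists. For $GL_m$ and polynomial coefficients of degree $d$, the latter is known from functor cohomology when $m\geq p^rd$ \cite{FS,FFSS,Cha,Tou}. In Section~\ref{sec:twisted} we replace this hypothesis by one that involves neither $p$ nor $r$. The reason is that twisting enlarges a weight without changing the number of its nonzero coordinates. We then extend the calculation to $GL_{m|n}$, using the invariant theory of a quiver with two vertices, and pass from tensors to induced modules by means of a Koszul complex. In Section~\ref{sec:kernels}, a parity argument shows that the cohomology of the Frobenius kernel has a good filtration, and this allows us to read off the ring. The general plan, reconstructing the cohomology of a normal subgroup from stable twisted cohomology, is familiar from the study of Torelli groups \cite{KRW}. The Koszul complex is the one underlying the Littlewood complexes of \cite{SSW}.

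\subsection{Two cautionary examples}

Neither the extra classes nor a bound on the degree can be dispensed with.

\begin{example}
For $GL_{1|1}$ the group $L_{(r)}$ is diagonalizable, and Lemma~\ref{lem:odd} gives
\[
\Hbul(GL_{1|1(r)},k)=k[x,y]^{L_{(r)}}=k[x^{p^r},y^{p^r},xy],\qquad \deg x=\deg y=1 .
\]
If $r\geq2$, then the entries of $\alpha_0$ are nilpotent. So the class $xy$, which is a nonzero multiple of $c_1$, is not in the image of $\ophi$.
\end{example}

\begin{example}
Let $r\geq2$ and $m=p^r-2$. We show in Proposition~\ref{prop:sharp} that the conclusions of Theorem~A fail in some degree less than $2m$. So among bounds independent of $p$ and $r$, ours is best possible up to a factor of two.
\end{example}

\subsection{Future work}

We do not determine the cohomology outside the stable range. It would be interesting to locate the first unstable class for $r\geq 2$. It is also natural to ask for analogues of the two theorems for the orthogonal, symplectic, and orthosymplectic groups.

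\section{Conventions}

\subsection{General conventions}

We treat the two theorems together. In the \emph{even case}, $n=0$, the prime $p$ is arbitrary, and $N=m\geq1$. In the \emph{super case}, $m,n\geq1$, $p\geq3$, and $N=\min(m,n)$. In the even case one omits all odd spaces, as well as $\beta$, the $t_j$, and the $c_j$. In particular, $\tV$ is then $(V_r)_{\mathrm{red}}$.

Set $G=GL_{m|n}$. The $r$-th power of the Frobenius morphism identifies $G/G_{(r)}$ with $L=GL(U_\zero)\times GL(U_\one)$. Given an $L$-module $M$, let $M^{[r]}$ be its pullback to $G$, regarded as a purely even superspace. Cohomology groups include the classes of both parities, and classes whose parity agrees with their degree commute with each other. Set $\cH^i=\opH^i(G_{(r)},k)$. This is an $L$-module, and there is a Lyndon--Hochschild--Serre spectral sequence (see \cite[\S5.1]{Dru13})
\begin{equation}\label{eq:LHS}
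\opH^a(L,\cH^b\otimes M)\Rightarrow\opH^{a+b}(G,M^{[r]}).
\end{equation}
Let $Q$ be the graded polynomial ring on the entries of $\alpha_0,\dots,\alpha_{r-1},\beta$ and on $t_1,\dots,t_N$. Write $R=k[\tV]=Q/I$. Degrees in these rings are written as superscripts.

\subsection{Good filtrations and invariants}

A dominant weight of $L$ has the form $\nu=([\lambda^\zero;\mu^\zero],[\lambda^\one;\mu^\one])$. For any weight $\nu$, let $\|\nu\|$ be the sum of the absolute values of its coordinates, and let its \emph{parity} be the sum of its last $n$ coordinates modulo $2$. If $\nu\leq\nu'$ are dominant, then $\|\nu\|\leq\|\nu'\|$. Write $\Delta(\nu)$ and $\nabla(\nu)$ for the Weyl and induced modules, and $\ell(\lambda)$ for the number of parts of a partition.

We use the following facts about reductive groups; see \cite[II.2.14, II.4, II.A]{Jan} and \cite{ABW}.
\begin{enumerate}
\item[(G1)] The group $\Ext^j(\Delta(\nu),\nabla(\nu'))$ is $k$ if $j=0$ and $\nu=\nu'$, and is zero otherwise. A module $X$ has a good filtration if and only if $\Ext^1(\Delta(\nu),X)=0$ for all $\nu$. It is enough to test those $\nu$ that lie below a dominant weight of $X$.
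\item[(G2)] Tensor products of modules with good filtrations have good filtrations. The $GL(W)\times GL(A)$-module $S(W\otimes A)$ has a filtration whose factors are the products of Schur modules $S_\lambda W\otimes S_\lambda A$.
\item[(G3)] A module $X$ with a good filtration has a functorial filtration with factors $\nabla(\nu)\otimes\Hom(\Delta(\nu),X)$. Hence, if a map between two such modules is surjective on every $\Hom(\Delta(\nu),-)$, then it is surjective, and by (G1) its kernel has a good filtration.
\end{enumerate}
We also use the following two theorems.
\begin{enumerate}
\item[(I)] (Donkin \cite{Don}.) Let $L$ act on a space of tuples consisting of linear maps between the spaces $U_\eps$, vectors $v\in U_\eps$, and covectors $w\in U_\eps^*$. The invariants are generated by the $\sigma_j(\omega)$, where $\omega$ is a closed path of maps, and by the $\langle w,\omega v\rangle$, where $\omega$ is any path. (To deduce this from the statement for quivers, attach the vectors and covectors to one more vertex, of dimension one.)
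\item[(F)] (\cite[Corollary 3.13, Theorem 4.10]{FS} and \cite[Theorems 1.7, 4.5]{FFSS}; see also \cite{Tou}.) Let $E_r$ be the graded space that is one-dimensional in each of the degrees $0,2,\dots,2p^r-2$. If $\dim W\geq p^rd$, then
\[
\Hbul\big(GL(W),(S^d(W\otimes A)\otimes S^d(W^*\otimes B))^{[r]}\big)\cong S^d(E_r\otimes A\otimes B),
\]
compatibly with the multigradings defined by bases of $A$ and $B$.
\end{enumerate}

\subsection{Characteristic classes}

Let $H\subseteq\cH$ be the commutative subring spanned by the classes whose parity agrees with their degree. The following facts are proved in \cite[Propositions 5.1.4, 6.1.1, Theorem 6.2.3, Corollary 6.2.4]{DK} in the super case, and in \cite[\S\S3, 5]{SFB1} in the even case.
\begin{enumerate}
\item[(C1)] There are classes $\bs\alpha_s\in\opH^{2p^s}(G,\gzero^{[r]})$ and $\bs\beta\in\opH^{p^r}(G,\gone^{[r]})$, natural with respect to direct sum decompositions of $U$. Their restrictions to $G_{(r)}$ are matrices over $H$ satisfying \eqref{eq:relations}. They define the $L$-equivariant homomorphism $\ophi\colon k[V_r]\to H$.
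\item[(C2)] For each $x\in V_r(k)$ there is an algebra homomorphism $\chi\colon H\to k$ such that $\chi\circ\ophi$ is evaluation at $x$. One can choose $\chi$ to factor through restriction along a homomorphism to $G_{(r)}$ from some $\mathbb{M}_{r;f}$ (from $\mathbb{G}_{a(r)}$ in the even case).
\end{enumerate}

\section{Covariants of commuting matrices}

\subsection{Framings}

Let $\bP$ be the graded algebra generated by symbols $\alpha_0,\dots,\alpha_{r-1},\beta$, of degrees $2,\dots,2p^{r-1},p^r$, subject to \eqref{eq:relations}. A point of $V_r$ is a $\bP$-supermodule structure on $U$. The algebra $\bP$ has the basis
\[
\Xi=\{\alpha_0^{j_0}\cdots\alpha_{r-1}^{j_{r-1}}\beta^l \;:\; 0\leq j_s<p,\ l\geq0\},
\]
where $l=0$ in the even case. Write $|\xi|$ for the degree of $\xi\in\Xi$. Distinct elements of $\Xi$ have distinct degrees, and $|\xi|\geq2$ unless $\xi=1$.

For $\eps\in\{\zero,\one\}$, fix finite-dimensional spaces $A_\eps$ and $B_\eps$. Let $a$ and $b$ run over bases of these spaces, and write $\overline{a},\overline{b}$ for their parities. Let $Z$ be the space of families of covectors $w_a\in U_{\overline a}^*$ and vectors $v_b\in U_{\overline b}$. Then
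\[
k[Z]=\textstyle\bigotimes_\eps S(U_\eps\otimes A_\eps\oplus U_\eps^*\otimes B_\eps).
\]
This is a module for $L\times K$, where $K=\prod_\eps GL(A_\eps)\times GL(B_\eps)$. Its part of polynomial degree $e$ is denoted $k[Z]_e$.

Let $\cF=\bigoplus\cF^i_e$ be the bigraded polynomial ring on the variables
\[
t_j\ \ (j\geq1)\qquad\text{and}\qquad x_{\xi,a,b}\ \ (\xi\in\Xi,\ \overline a+\overline b\equiv|\xi| \bmod 2),
\]
of bidegrees $(i,e)=(2j,0)$ and $(|\xi|,2)$, respectively. For each $\xi$, the $x_{\xi,a,b}$ span the $K$-module $\bigoplus_\eps A_\eps\otimes B_{\eps+|\xi|}$. There is a $K$-equivariant algebra homomorphism
\begin{equation}\label{eq:FtoQ}
\cF\longrightarrow(Q\otimes k[Z])^L,\qquad x_{\xi,a,b}\mapsto\langle w_a,\xi v_b\rangle,
\end{equation}
which sends $t_j$ to $t_j$ for $j\leq N$ and to zero for $j>N$. Let $D\subseteq\cF$ be the subring generated by the contractions $x_{1,a,b}$. It maps to $k[Z]$. Set
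\[
\oF=\cF\otimes_Dk\qquad\text{and}\qquad k[Y]=k[Z]\otimes_Dk .
\]
By (G2), each $\oF{}^i_e$ has a good filtration as a $K$-module. It is zero if $e>i$.

\begin{lemma}\label{lem:independence}
The map $\cF^i_e\to R\otimes k[Z]$ is injective if $i+e\leq N$. The map $\oF{}^i_e\to R\otimes k[Y]$ is injective if $i\leq N$.
\end{lemma}

\begin{proof}
Let $0\neq f\in\cF^i_e$, and let $\Sigma$ be the set of variables dividing some fixed monomial of $f$. Then $f$ remains nonzero when the variables outside $\Sigma$ are set to zero. So it is enough to find a point of $\tV\times Z$ at which the variables in $\Sigma$ take arbitrary prescribed values and all other variables vanish. We construct it as a direct sum of supermodules equipped with vectors and covectors. The values of the $x_{\xi,a,b}$ add under direct sums.

For each $x_{\xi,a,b}\in\Sigma$, take the supermodule $\bP/\bP_{>|\xi|}$, with parities arranged so that $1$ has parity $\overline b$. Let $v_b$ be a multiple $y\cdot1$, let $w_a$ be the coefficient of $\xi$, and let all other vectors and covectors be zero. On this summand $x_{\xi,a,b}=y$, every other $x$-variable vanishes, and $\alpha_{r-1}$ is nilpotent. Its even and odd dimensions are at most $\lfloor|\xi|/2\rfloor+1$. This is $1$ if $\xi=1$, and is at most $|\xi|$ otherwise.

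If $t_h$ is the last $t$-variable in $\Sigma$, add $h$ copies of $k^{1|1}$ with zero vectors and covectors. On the $j$-th copy let $\alpha_{r-1}$ be a scalar $y_j$, let the other $\alpha_s$ be zero, and let $\beta^2=-y_j^p$. Suitable $y_j$ give arbitrary values to $t_1,\dots,t_h$, and the later $t_j$ vanish.

The even and odd dimensions used so far are at most $i+e$, so we can complete the sum to $U$ with a summand on which everything is zero. For the second statement, identify $\oF$ with the polynomial ring on the variables other than the $x_{1,a,b}$. Then the dimensions used are at most $i$, and the point constructed lies in $\tV\times Y$.
\end{proof}

\subsection{Removing the contractions}

Call a dominant weight $\nu=([\lambda^\zero;\mu^\zero],[\lambda^\one;\mu^\one])$ \emph{admissible} if $\ell(\lambda^\eps)\leq\dim A_\eps$ and $\ell(\mu^\eps)\leq\dim B_\eps$ for each $\eps$. In that case set $\nabla_K(\nu)=\bigotimes_\eps S_{\lambda^\eps}A_\eps\otimes S_{\mu^\eps}B_\eps$, and let $\Delta_K(\nu)$ be the Weyl module for $K$ with the same highest weight.

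\begin{lemma}\label{lem:harmonics}
Suppose $\dim A_\eps+\dim B_\eps\leq N$ for each $\eps$. Then $k[Z]$ is free over $D$, and $k[Y]_e$ has a filtration as an $L\times K$-module with one factor $\nabla(\nu)\otimes\nabla_K(\nu)$ for each admissible $\nu$ with $\|\nu\|=e$. In particular, for such $\nu$,
\begin{equation}\label{eq:extract}
\Hom_K(\Delta_K(\nu),k[Y]_e)\cong\nabla(\nu)\qquad\text{and}\qquad\Ext^{>0}_K(\Delta_K(\nu),k[Y]_e)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Everything is a tensor product over $\eps$, so we may assume $L=GL_m$. Let $u_1,\dots,u_m$ be the standard basis of $U$. By (G2), the highest weight vectors of weight $\lambda$ in $S(U\otimes A)$ form a copy of $S_\lambda A$. They involve only the variables $u_j\otimes a$ with $j\leq\dim A$. Likewise the highest weight vectors of weight $[\varnothing;\mu]$ in $S(U^*\otimes B)$ form a copy of $S_\mu B$, and they involve only the $u_j^*\otimes b$ with $j>m-\dim B$.

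These two sets of variables and the contractions are algebraically independent. Indeed, the two ranges of $j$ are disjoint. So once the square matrix $(u_j\otimes a)_{j\leq\dim A}$ is invertible, the contractions can be given arbitrary values by adjusting the $u_j^*\otimes b$ with $j\leq\dim A$. Multiplication therefore gives injections
\[
D\otimes S_\lambda A\otimes S_\mu B\longrightarrow\Hom_L(\Delta([\lambda;\mu]),k[Z]).
\]
In characteristic zero these maps are bijective and account for all highest weight vectors, by the classical separation of variables for $m\geq\dim A+\dim B$ \cite[\S3]{HTW}. Since $k[Z]$ has a good filtration, the graded dimensions involved do not depend on the characteristic. So the same is true over $k$.

By (G3), $k[Z]$ now has a filtration by $L\times K$-stable $D$-submodules with factors $D\otimes\nabla(\nu)\otimes\nabla_K(\nu)$. This proves the first two claims, and \eqref{eq:extract} follows from (G1) for $K$.
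\end{proof}

\section{Cohomology with Frobenius twisted coefficients}\label{sec:twisted}

\subsection{The odd filtration}

\begin{lemma}\label{lem:odd}
Let $G'$ be $G$ or $G_{(r)}$, let $L'$ be its even subgroup, and let $M$ be an $L$-module. There is a natural multiplicative spectral sequence converging to $\Hbul(G',M^{[r]})$ whose initial term, in cohomological degree $i$ and filtration degree $j$, is
\[
\opH^{i-j}\big(L',S^j(\gone^*)\otimes M^{[r]}\big).
\]
It has a natural multiplicative edge map $\iota\colon(S^j(\gone^*)\otimes M^{[r]})^{L'}\to\opH^j(G',M^{[r]})$.
\end{lemma}

\begin{proof}
The odd elements of $k[G']$ generate a nilpotent Hopf ideal. Its powers define a filtration of the Hochschild complex that is finite in each degree. The associated graded complex is the Hochschild complex of $L'\ltimes\gone$, where $\gone$ is viewed as a purely odd additive supergroup. The $j$-th cohomology group of $\gone$ is $S^j(\gone^*)$, and it lies in filtration degree $j$. So the spectral sequence of the semidirect product collapses in each filtration degree, which gives the stated term.

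The filtration degree modulo $2$ is the parity. Hence each nonzero differential raises $j$ by at least $2$, while it raises $i$ by $1$. The terms with $i=j$ therefore consist of permanent cycles. They give the last step of the filtration on $\opH^j(G',M^{[r]})$.
\end{proof}

\begin{lemma}\label{lem:weights}
Every weight $\nu$ of the $L$-module $\cH^i$ satisfies $\|\nu\|\leq i$.
\end{lemma}

\begin{proof}
Combine Lemma~\ref{lem:odd} with the May spectral sequence for $L_{(r)}$ \cite[I.9.13--14]{Jan}. Before the twist is removed, each weight of $\cH^i$ is a weight of a monomial of degree $i$ in certain generators. The generators of degree one have weights $p^s\gamma$ with $s<r$, and those of degree two have weights $p^s\gamma$ with $s\leq r$, where $\gamma$ is a weight of $\g$. Since $\|\gamma\|\leq2$, each generator contributes at most $p^r$ times its degree to the norm.
\end{proof}

\subsection{Stability}

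Call a map of complexes \emph{$c$-stable} if in cohomology it is bijective in degrees at most $c$ and injective in degree $c+1$. Equivalently, its fibre has cohomology only in degrees at least $c+2$. This property is preserved by extensions and by taking the hypercohomology of a group.

\begin{lemma}\label{lem:connectivity}
Let $F$ and $F'$ be homogeneous strict polynomial functors. Suppose that for every $m'$, each weight of $F(k^{m'})$ has at most $d$ nonzero coordinates and each weight of $F'(k^{m'})$ has at most $d'$. Then for $m'\geq m\geq1$ the restriction map
\[
\Ext^\bullet_{GL_{m'}}\big(F(k^{m'}),F'(k^{m'})\big)\longrightarrow\Ext^\bullet_{GL_m}\big(F(k^m),F'(k^m)\big)
\]
is $(2m-d-d')$-stable.
\end{lemma}

\begin{proof}
We may assume that $F$ and $F'$ have the same degree, since otherwise both sides vanish. Set $X=F(k^{m'})$ and $X'=F'(k^{m'})$. We first claim that for every partition $\lambda$,
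\begin{equation}\label{eq:rows}
\Ext^j(X,\nabla(\lambda))=0\ \text{ for } j<\ell(\lambda)-d,\qquad \Ext^j(\Delta(\lambda),X')=0\ \text{ for } j<\ell(\lambda)-d'.
\end{equation}
The first group equals $\Ext^j_{\mathsf B}(X,k_\lambda)$ for a Borel subgroup $\mathsf B$ \cite[II.4.7]{Jan}. If it is nonzero, then for some weight $\gamma$ of $X$ the difference $\gamma-\lambda$ is a weight of $\opH^j(\mathsf U,k)$, where $\mathsf U$ is the unipotent radical of $\mathsf B$. Filter $\mathsf U$ with root subgroups as factors, and use the cohomology of $\mathbb{G}_a$ \cite[I.4.27]{Jan}. This shows that $\gamma-\lambda$ is a sum of at most $j$ terms, each of which is a root multiplied by a power of $p$. Each such term has only one negative coordinate, whereas $\gamma-\lambda$ has at least $\ell(\lambda)-d$. This proves the first statement. The second follows by contravariant duality.

The restriction map is induced by the exact functor on polynomial modules that retains the weights supported in the first $m$ coordinates. Let $\Fib(-,-)$ be the fibre of the induced map on derived Hom complexes. The functor sends $\Delta(\lambda)$ and $\nabla(\lambda)$ to the modules of the same name if $\ell(\lambda)\leq m$, and to zero otherwise. By (G1), $\Fib(\Delta(\lambda),\nabla(\mu))$ is $k$ in degree zero if $\lambda=\mu$ and $\ell(\lambda)>m$, and it is acyclic otherwise.

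The $\Delta(\lambda)$ and $\nabla(\lambda)$ form dual exceptional collections. So in the derived category $X$ is an iterated extension of the objects $\Ext^j(X,\nabla(\lambda))^*\otimes\Delta(\lambda)[j]$, and $X'$ is an iterated extension of the objects $\Ext^{j'}(\Delta(\lambda),X')\otimes\nabla(\lambda)[-j']$. Hence $\Fib(X,X')$ is an iterated extension of the complexes
\begin{equation}\label{eq:fibre}
\Ext^j(X,\nabla(\lambda))\otimes\Ext^{j'}(\Delta(\lambda),X')[-j-j'],\qquad\ell(\lambda)>m .
\end{equation}
By \eqref{eq:rows} these lie in degrees at least $2m+2-d-d'$.
\end{proof}

\begin{proposition}\label{prop:stability}
Let $m'\geq m$ and $n'\geq n$, with $n'=0$ in the even case. Let $G'$ and $Z'$ be defined using $k^{m'|n'}$ and the same spaces $A_\eps,B_\eps$. Then restriction
$\opH^i(G',k[Z']_e^{[r]})\to\opH^i(G,k[Z]_e^{[r]})$
is bijective for $i+e\leq2N$.
\end{proposition}

\begin{proof}
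It is enough to change $m$ and $n$ one at a time, and by symmetry we may assume $n'=n$. As a $GL(U_\zero)$-module, $S^j(\gone^*)\otimes k[Z]_e^{[r]}$ is a direct sum of modules $F(U_\zero)^*\otimes F'(U_\zero)$, with $F$ and $F'$ independent of $m$. Twisting does not change the number of nonzero coordinates of a weight, so Lemma~\ref{lem:connectivity} applies with $d+d'\leq j+e$. Thus restriction is $(2m-j-e)$-stable on the cohomology of the first factor of $L$, and hence on the cohomology of $L$. In Lemma~\ref{lem:odd} this term is shifted by $j$. So the map of filtered Hochschild complexes is $(2m-e)$-stable on each graded piece, and therefore is $(2m-e)$-stable.
\end{proof}

\subsection{An upper bound in large rank}

\begin{proposition}\label{prop:bound}
Fix $i$, $e$, and the spaces $A_\eps,B_\eps$. If $N$ is sufficiently large, then
\[
\dim\opH^i(G,k[Z]_e^{[r]})\leq\dim\cF^i_e .
\]
\end{proposition}

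\begin{proof}
In the even case this is (F), because $E_r$ and $\bP$ have the same graded dimension. In the super case we calculate the initial term in Lemma~\ref{lem:odd}.

Let $U[\tau]=\bigoplus_{l\geq0}U\tau^l$, where $U\tau^l$ has degree $l$ and has its parity shifted by $l$. Each $\beta\in\gone$ defines an even linear map $U[\tau]\to U$ by $u\tau^l\mapsto\beta^lu$. Consider functors of the form $F(U)=F_\zero(U_\zero)\otimes F_\one(U_\one)$, with $F_\zero$ and $F_\one$ strict polynomial. Applying such a functor $F'$ to these linear maps gives a graded $L$-module map $F'(U[\tau])\to k[\gone]\otimes F'(U)$. Let $C=k[y_1,y_2,\dots]$ with $\deg y_h=2h$, and map $C$ to $k[\gone]$ by $y_h\mapsto\sigma_h(\beta^2|_{U_\zero})$. We obtain a graded map
\begin{equation}\label{eq:vartheta}
C\otimes\Ext_L^\bullet\big(F(U),F'(U[\tau])\big)\longrightarrow\Ext_L^\bullet\big(F(U),k[\gone]\otimes F'(U)\big),
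\end{equation}
natural in $F$ and $F'$. We claim that in any fixed degree $j$ of $k[\gone]$, it is an isomorphism once $N$ is large.

The functor $F$ has a finite resolution by summands of sums of products of divided powers, and $F'$ has a finite coresolution by summands of sums of products of symmetric powers \cite[\S\S2--3]{FS}. These do not depend on $N$, and evaluation on $U$ or $U[\tau]$ is exact. So we may assume that $F(U)^*\otimes F'(U)$ is a multihomogeneous component of the coordinate ring of a space of vectors $v_b$ and covectors $w_a$. By (G2), both sides of \eqref{eq:vartheta} then vanish in positive cohomological degrees. In degree zero, (I) shows that the left side is generated by the $y_h$ and by contractions. These map to the functions
\[
\sigma_h(\beta^2|_{U_\zero})\qquad\text{and}\qquad\langle w_a,\beta^lv_b\rangle ,
\]
which generate the right side, again by (I). On $\tV\times Z$ these functions become $\pm t_h^{p^r}$ and $x_{\beta^l,a,b}$. By Lemma~\ref{lem:independence} they satisfy no relation of a given degree when $N$ is large. This proves the claim.

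Now take $F$ and $F'$ to be Frobenius twists of divided and symmetric powers, so that the modules $F(U)^*\otimes F'(U)$ are the components of $k[Z]_e^{[r]}$. Passing from $F'(U)$ to $F'(U[\tau])$ replaces $A_\eps$ by $\bigoplus_lA_{\eps+l}$, where the $l$-th summand has degree $p^rl$ because of the twist. Apply (F) to both factors of $L$. In the degrees that concern us, the initial term in Lemma~\ref{lem:odd} then has the same dimensions as
\[
C\otimes S\Big(\bigoplus_{\eps}\bigoplus_{l\geq0}E_r\otimes A_{\eps+l}\otimes B_\eps\Big),
\]
with the $l$-th summand shifted up in degree by $p^rl$. The spaces $E_r$, shifted in this way, have the same graded dimension as $\bP$. So this ring has the same bigraded dimension as $\cF$.
\end{proof}

\subsection{The classes \texorpdfstring{$c_j$}{cj}}

In characteristic zero, the invariants $S(\gone^*)^L$ form the cohomology ring of $\g$ relative to $\gzero$ \cite{BKN}. In our setting they supply the classes missing from $\ophi$.

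\begin{lemma}\label{lem:cj}
In the super case there is a constant $\kappa\neq0$, independent of $m$ and $n$, such that the classes $c_j=\kappa^j\,\iota(\sigma_j(\beta^2|_{U_\zero}))\in\opH^{2j}(G,k)$ satisfy
\[
c_j^{\,p^r}=\ophi\big(\sigma_j(\alpha_{r-1}|_{U_\zero})\big)^p
\]
after restriction to $G_{(r)}$.
\end{lemma}

\begin{proof}
Let $\g_\pm$ be the two blocks of $\gone$. The $p^r$-th power map $(\g_\pm^*)^{[r]}\to S^{p^r}(\gone^*)$ is $L$-equivariant, so $\iota$ turns it into a class $\bs\beta'_\pm\in\opH^{p^r}(G,\g_\pm^{[r]})$. This class is nonzero. Indeed, on the odd additive subgroup defined by a matrix unit of $\g_\pm$, whose cohomology ring is $k[y]$, the corresponding entry restricts to $y^{p^r}$.

For large $N$, the space $\opH^{p^r}(G,\g_\pm^{[r]})$ has dimension at most one by Proposition~\ref{prop:bound}, since $\beta$ is the only element of $\Xi$ of odd degree at most $p^r$. The blocks $\bs\beta_\pm$ of $\bs\beta$ are nonzero by (C2). Hence $\bs\beta'_\pm=\kappa_\pm\bs\beta_\pm$ with $\kappa_\pm\neq0$. By naturality, this equation holds with the same constants for all $m$ and $n$.

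Thus, in $H$, the edge map sends the $p^r$-th power of a coordinate on $\g_\pm$ to $\kappa_\pm$ times the image of that coordinate under $\ophi$. The polynomial $\sigma_j(\beta^2|_{U_\zero})$ has coefficients in $\mathbb{F}_p$ and has degree $j$ in each block. So
\[
\iota(\sigma_j(\beta^2|_{U_\zero}))^{p^r}=(\kappa_+\kappa_-)^j\,\ophi(\sigma_j(\beta^2|_{U_\zero}))=(-\kappa_+\kappa_-)^j\,\ophi(\sigma_j(\alpha_{r-1}|_{U_\zero}))^p ,
\]
where we used \eqref{eq:relations} and $\sigma_j(X^p)=\sigma_j(X)^p$. Choose $\kappa$ with $\kappa^{p^r}=-(\kappa_+\kappa_-)^{-1}$.
\end{proof}

Let $\Theta\colon Q\to H$ be the $L$-equivariant homomorphism given by $\ophi$ and $t_j\mapsto c_j$. If $x$ and $\chi$ are as in (C2), then Lemma~\ref{lem:cj} shows that $\chi\circ\Theta$ is evaluation at the unique point of $\tV$ above $x$. Therefore
\begin{equation}\label{eq:kernel}
\ker\Theta\subseteq I .
\end{equation}

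\subsection{Calculation of twisted cohomology}

Each $\xi\in\Xi$ defines a cup product $\bs\xi\in\opH^{|\xi|}(G,\g^{[r]})$ of the classes $\bs\alpha_s$ and $\bs\beta$, formed using matrix multiplication in $\g$. Send $x_{\xi,a,b}$ to the image of $\bs\xi$ under the map $\g\to k[Z]_2$, $X\mapsto\langle w_a,Xv_b\rangle$, and send $t_j$ to $c_j$. This defines a $K$-equivariant algebra homomorphism
\begin{equation}\label{eq:FtoH}
\cF\longrightarrow\Hbul(G,k[Z]^{[r]}),
\end{equation}
which is compatible with restriction to smaller $m$ and $n$. Its composite with restriction to $G_{(r)}$ is the composite of \eqref{eq:FtoQ} with $\Theta\otimes1$.

\begin{theorem}\label{thm:twisted}
The map $\cF^i_e\to\opH^i(G,k[Z]_e^{[r]})$ is an isomorphism for $i+e\leq2N$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:stability} we may take $N$ as large as we like. The map is then injective by \eqref{eq:kernel} and Lemma~\ref{lem:independence}. It is bijective by Proposition~\ref{prop:bound}.
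\end{proof}

\begin{corollary}\label{cor:induced}
Suppose $\dim A_\eps+\dim B_\eps\leq N$ for each $\eps$, and suppose $i+e<2N$.
\begin{enumerate}
\item The map \eqref{eq:FtoH} induces an isomorphism $\oF{}^i_e\cong\opH^i(G,k[Y]_e^{[r]})$.
\item If $\nu$ is admissible and $\|\nu\|=e$, then
$\opH^i(G,\nabla(\nu)^{[r]})\cong\Hom_K(\Delta_K(\nu),\oF{}^i_e)$.
This group is zero unless $\nu$ has the same parity as $i$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $D_2$ be the span of the contractions. By Lemma~\ref{lem:harmonics}, the Koszul complex with terms $\Lambda^l(D_2)\otimes k[Z]_{e-2l}$ resolves $k[Y]_e$. It gives a spectral sequence
\[
E_1^{-l,q}=\Lambda^l(D_2)\otimes\opH^q(G,k[Z]_{e-2l}^{[r]})\Rightarrow\opH^{q-l}(G,k[Y]_e^{[r]}).
\]
The terms of $E_2$ of total degree at most $i$ are calculated from groups $\opH^q(G,k[Z]_{e'}^{[r]})$ with $q+e'\leq i+e+1\leq2N$. By Theorem~\ref{thm:twisted}, these terms are Koszul homology groups of the free $D$-module $\cF$. They vanish for $l>0$ and are given by $\oF$ for $l=0$. This proves (1).

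For (2), calculate the cohomology of $G\times K$ with coefficients in $k[Y]_e^{[r]}\otimes\Delta_K(\nu)^*$ in two ways. Taking $K$-cohomology first gives $\Hbul(G,\nabla(\nu)^{[r]})$, by \eqref{eq:extract}. Taking $G$-cohomology first gives $\Hom_K(\Delta_K(\nu),\oF{}^i_e)$ in degree $i$, because (1) applies in all degrees up to $i$ and $\oF$ has a good filtration. Finally, the degree of $x_{\xi,a,b}$ is congruent to $\overline a+\overline b$ modulo $2$, and the degree of $t_j$ is even. So the Hom group vanishes unless $i\equiv|\lambda^\one|+|\mu^\one|$ modulo $2$.
\end{proof}

Any dominant $\nu$ with $\|\nu\|\leq N$ can be treated in this way, by taking $\dim A_\eps=\ell(\lambda^\eps)$ and $\dim B_\eps=\ell(\mu^\eps)$. We say that these spaces are \emph{adapted} to $\nu$.

\section{The cohomology of the Frobenius kernels}\label{sec:kernels}

\subsection{Good filtrations}

\begin{theorem}\label{thm:good}
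Let $i<N$. Then all weights of $\cH^i$ have the same parity as $i$, and $\cH^i$ has a good filtration. For every $L$-module $M$ with a good filtration, restriction is an isomorphism
\begin{equation}\label{eq:edge}
\opH^i(G,M^{[r]})\cong(\cH^i\otimes M)^L .
\end{equation}
\end{theorem}

\begin{proof}
We argue by induction on $i$. Let $M$ have a good filtration. By the inductive hypothesis and (G2), the rows $b<i$ of \eqref{eq:LHS} are concentrated in the column $a=0$. This gives \eqref{eq:edge}, and also an injection
\begin{equation}\label{eq:H1}
\opH^1(L,\cH^i\otimes M)\hookrightarrow\opH^{i+1}(G,M^{[r]}).
\end{equation}

The module $\cH^i$ is the direct sum of two submodules according to the parity of the weights. Suppose the summand whose parity differs from that of $i$ is nonzero. It receives a nonzero map from a Weyl module, so $(\cH^i\otimes\nabla(\nu))^L\neq0$ for some $\nu$ whose parity differs from that of $i$. By Lemma~\ref{lem:weights}, $\|\nu\|\leq i$. This contradicts \eqref{eq:edge} and Corollary~\ref{cor:induced}.

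By (G1) and Lemma~\ref{lem:weights}, it remains to show that $\opH^1(L,\cH^i\otimes\nabla(\nu))=0$ whenever $\|\nu\|\leq i$. If the parity of $\nu$ differs from that of $i$, then the centre of $L$ has no nonzero fixed vector in $\cH^i\otimes\nabla(\nu)$, and the group vanishes. Otherwise the parity of $\nu$ differs from that of $i+1$. Since $(i+1)+\|\nu\|\leq2i+1<2N$, the group vanishes by \eqref{eq:H1} and Corollary~\ref{cor:induced}.
\end{proof}

\begin{corollary}\label{cor:character}
Let $i<N$, and let $\nu=([\lambda^\zero;\mu^\zero],[\lambda^\one;\mu^\one])$. For each $\eps$ let $\bs a_\eps$ and $\bs b_\eps$ be infinite sets of variables of parity $\eps$. The multiplicity of $\nabla(\nu)$ in a good filtration of $\cH^i$ is the coefficient of $q^i\prod_\eps s_{\lambda^\eps}(\bs a_\eps)s_{\mu^\eps}(\bs b_\eps)$ in
\[
\prod_{j\geq1}\frac1{1-q^{2j}}\ \prod_{1\neq\xi\in\Xi}\ \prod_{\overline a+\overline b\equiv|\xi|}\frac1{1-q^{|\xi|}ab}.
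\]
The first product is omitted in the even case.
\end{corollary}

\begin{proof}
Both numbers are zero if $\|\nu\|>i$. Otherwise the multiplicity is $\dim(\cH^i\otimes\nabla(\nu^*))^L$, where $\nu^*$ is obtained by interchanging each $\lambda^\eps$ with $\mu^\eps$. By \eqref{eq:edge} and Corollary~\ref{cor:induced}, this is the multiplicity of $\nabla_K(\nu^*)$ in $\oF{}^i$. The displayed product is the character of $\oF$, and it is symmetric in $\bs a$ and $\bs b$.
\end{proof}

In the even case the degrees $|\xi|$ for $\xi\neq1$ are $2,4,\dots,2p^r-2$. The Cauchy identity for Kronecker products then gives the formula in Theorem~A. This proves part (3) of both theorems.

\subsection{The ring structure}

\begin{theorem}\label{thm:ring}
Let $i<N$. Then $\Theta\colon Q^i\to\cH^i$ is surjective, its kernel is $I^i$, and $I^i$ has a good filtration.
\end{theorem}

\begin{proof}
Let $\nu$ be dominant with $e=\|\nu\|\leq i$, and choose $A_\eps,B_\eps$ adapted to $\nu$. By Lemma~\ref{lem:harmonics}, $k[Y]_e$ has a good filtration. So Corollary~\ref{cor:induced} and \eqref{eq:edge} show that the composite
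\begin{equation}\label{eq:split}
\oF{}^i_e\longrightarrow(Q^i\otimes k[Y]_e)^L\xrightarrow{\ \Theta\otimes1\ }(\cH^i\otimes k[Y]_e)^L
\end{equation}
is an isomorphism of $K$-modules. Thus the second map is a split surjection of $K$-modules. Applying $\Hom_K(\Delta_K(\nu),-)$ and \eqref{eq:extract}, we find that
\[
(Q^i\otimes\nabla(\nu))^L\longrightarrow(\cH^i\otimes\nabla(\nu))^L
\]
is surjective. For $\|\nu\|>i$ the target is zero by Lemma~\ref{lem:weights}. Both $Q^i$ and $\cH^i$ have good filtrations, so (G3) shows that $\Theta$ is surjective in degree $i$ and that its kernel there has a good filtration.

By \eqref{eq:kernel}, the map $Q^i\to R^i$ now factors through $\cH^i$. Let $X$ be the kernel of $\cH^i\to R^i$, and suppose $X\neq0$. Then $(X\otimes\nabla(\nu))^L\neq0$ for some $\nu$ with $e=\|\nu\|\leq i$. Choosing spaces adapted to $\nu$, we get $(X\otimes k[Y]_e)^L\neq0$ by \eqref{eq:extract}. Since the composite \eqref{eq:split} is an isomorphism, some nonzero element of $\oF{}^i_e$ maps to zero in $R\otimes k[Y]$. This contradicts Lemma~\ref{lem:independence}.
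\end{proof}

This proves part (1) of both theorems. Part (4) follows at once. A class of degree $i<N$ is a function on $\tV$. If all the stated restrictions of the class vanish, then it is killed by every $\chi$ in (C2), so the function is zero.

\subsection{Relations}

\begin{theorem}\label{thm:relations}
Let $J\subseteq Q$ be the ideal generated by the entries of the relations \eqref{eq:relations} and by $I\cap Q^L$. Then $J^i=I^i$ for $i<N$.
\end{theorem}

\begin{proof}
Clearly $J\subseteq I$. The module $I^i$ has a good filtration, and its weights satisfy $\|\nu\|\leq i$. So it is a quotient of a direct sum of indecomposable tilting modules whose highest weights satisfy the same bound \cite[II.E]{Jan}. Each of these is a summand of a tensor product of exterior powers of the $U_\eps$ and $U_\eps^*$, of total degree $e\leq i$. Hence $I^i$ is spanned by the images of $L$-module maps from tensor products of $e\leq i$ copies of the $U_\eps$ and $U_\eps^*$. The dual of such a tensor product is a summand of $k[Z]_e$ for suitable $A_\eps,B_\eps$. It is therefore enough to show that
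\[
(I^i\otimes k[Z]_e)^L\subseteq J\otimes k[Z]\qquad\text{for } e\leq i .
\]

By (I), the ring $(Q\otimes k[Z])^L$ is generated by $Q^L$ and by the functions $\langle w_a,\omega v_b\rangle$, where $\omega$ is a word in the $\alpha_s$ and $\beta$. Modulo $J$, each word is a scalar multiple of an element of $\Xi$. Moreover, Theorems~\ref{thm:twisted}, \ref{thm:good}, and \ref{thm:ring} together show that
\begin{equation}\label{eq:covariants}
\cF^j_{e'}\cong(R^j\otimes k[Z]_{e'})^L\qquad\text{for } j<N \text{ and } j+e'\leq2N .
\end{equation}
Taking $e'=0$, we see that each element of $Q^L$ of degree less than $N$ is congruent modulo $J$ to a polynomial in the $t_j$. So any $f\in(I^i\otimes k[Z]_e)^L$ is congruent modulo $J\otimes k[Z]$ to the image of some $f_0\in\cF^i_e$. Then $f_0$ maps to zero in $R\otimes k[Z]$, and $f_0=0$ by \eqref{eq:covariants}.
\end{proof}

This proves Theorem~B(2). In the even case, commuting nilpotent matrices are simultaneously strictly triangular, so every invariant of positive degree vanishes on $V_r$. By (I), the ideal they generate is generated by the $\sigma_j(\omega)$. This gives Theorem~A(2), and completes the proofs of Theorems~A and~B.

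\subsection{The size of the stable range}

\begin{proposition}\label{prop:sharp}
Let $r\geq2$, $n=0$, and $m=p^r-2$. Then $\opH^{2m-1}(G,\g^{[r]})\neq0$. Consequently, either $\cH^{2m-1}\neq0$, or $\cH^i$ has no good filtration for some $i<2m-1$.
\end{proposition}

\begin{proof}
Set $m'=p^r$, and let $X$ be the $r$-th Frobenius twist of the natural module for $GL_{m'}$. The only partitions of $p^r$ with more than $m$ parts are the hooks $\lambda=(p^r-j,1^j)$ with $j\in\{m,m+1\}$. The modules $\nabla(p^r-j,1^j)$ are the cycles in the exact Koszul complex with terms $\Lambda^j\otimes S^{p^r-j}$. The functor $\Ext^\bullet(X,-)$ vanishes on the terms with $0<j<p^r$, and it takes the value $k$ in degree zero on $S^{p^r}$ \cite[Theorems 2.10, 2.13]{FS}. Hence $\Ext^\bullet(X,\nabla(p^r-j,1^j))$ is $k$ in degree $j$, and by duality so is $\Ext^\bullet(\Delta(p^r-j,1^j),X)$. By \eqref{eq:fibre}, the cohomology of $\Fib(X,X)$ is one-dimensional in each of the degrees $2m$ and $2m+2$.

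The space $\Ext^{2m}_{GL_{m'}}(X,X)$ is one-dimensional by (F). It contains the class $\bs\xi$ for $\xi=\alpha_0^{p-2}\alpha_1^{p-1}\cdots\alpha_{r-1}^{p-1}$. This monomial acts nontrivially on $\bP/(\alpha_0^{p-1})$, which has dimension $p^r-p^{r-1}\leq m$. By (C2), the restriction of $\bs\xi$ to $GL_m$ is nonzero. So restriction is injective in degree $2m$, and the connecting map
\[
\opH^{2m-1}(G,\g^{[r]})\longrightarrow\opH^{2m}(\Fib(X,X))=k
\]
is surjective. If every $\cH^i$ with $i<2m-1$ has a good filtration, then \eqref{eq:LHS} identifies the source with $(\cH^{2m-1}\otimes\g)^L$, and so $\cH^{2m-1}\neq0$.
\end{proof}

\end{document}
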